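\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{array,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aff}{\mathrm{Aff}_+(\R)}
\newcommand{\ergdim}{\mathrm{ergdim}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ff}{\mathcal{F}}

\begin{document}

\title{On the ergodic dimension of lattices in $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\SL_3(\Z)$, and every other lattice in $\SL_3(\R)$, has ergodic
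dimension $3$ in the sense of Gaboriau. In fact, all free probability measure
preserving actions of $\SL_3(\Z)$ have geometric dimension $3$. It follows that no
infinite Kazhdan lattice in a linear semisimple real Lie group has ergodic
dimension $2$.
\end{abstract}

\maketitle

\section*{Introduction}

A countable group may lose a large part of its dimension when only the orbits of
its measure preserving actions are remembered. To quantify this, Gaboriau
\cite[D\'ef.~3.18 and 6.4]{Ga02} defined the \emph{geometric dimension} of a free
probability measure preserving (p.m.p.) action of a group $\Gamma$ on $(X,\mu)$. It
is the least dimension of a measurable field of contractible simplicial complexes
over $X$ on which $\Gamma$ acts with a Borel fundamental domain. The \emph{ergodic
dimension} $\ergdim(\Gamma)$ is the minimum of these numbers over all free p.m.p.\
actions. It is an invariant of measure equivalence, so it takes the same value on
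all the lattices of a given Lie group.

The first results on this invariant are older than its definition. By Ornstein and
Weiss \cite{OW}, infinite amenable groups have ergodic dimension $1$. Adams and
Spatzier \cite{AS} then showed that infinite groups with Kazhdan's property (T) have
ergodic dimension at least $2$. Higher lower bounds came with Gaboriau's theory of
$\ell^2$-Betti numbers $\beta_p^{(2)}$ for equivalence relations, and they can be
summarized as follows.

\begin{proposition}[Gaboriau \cite{Ga02,Ga10}, Gaboriau--No\^us \cite{GN}]
\label{prop:known}
If a subgroup $\Lambda\subseteq\Gamma$ has $\beta^{(2)}_p(\Lambda)>0$, then
$\ergdim(\Gamma)\geq p$. If in addition $\beta^{(2)}_p(\Gamma)=0$, then
$\ergdim(\Gamma)\geq p+1$.
\end{proposition}

This determines the ergodic dimension of products of free groups and of
$\mathrm{Out}(F_n)$, see \cite{GN}. In the other direction, Conley, Gaboriau, Marks
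and Tucker-Drob \cite{CGMT} proved that the free p.m.p.\ actions of the fundamental
group of a compact aspherical manifold of dimension $d\geq 2$ have geometric
dimension at most $d-1$. In particular, for a closed aspherical $3$-manifold the
cohomological dimension $3$ always drops.

These results leave open the smallest case among the simple real Lie groups of
higher rank. The group $\SL_3(\Z)$ has property (T), and it acts properly on
Soul\'e's contractible complex of dimension $3$ \cite{So}. All its $\ell^2$-Betti
numbers vanish, and to our knowledge no subgroup with $\beta_2^{(2)}>0$ has been
found. Its evident subgroups of infinite index and virtual cohomological dimension
$3$, the Heisenberg group and $\Z^2\rtimes\SL_2(\Z)$, have ergodic dimension at most
$2$.

\begin{question}\label{question}
Is the ergodic dimension of $\SL_3(\Z)$ equal to $2$ or to $3$?
\end{question}

In this paper we show that the answer is $3$ (Theorem~\ref{maintheorem}). Together
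with the bounds recalled above, this gives the following.

\begin{corollary}\label{maincorollary}
The groups listed below have the following dimensions.
\begin{center}
\begin{tabular}{c|c|c}
Group & ergodic & geometric dimension of\\
 & dimension & any free p.m.p.\ action\\
\hline
finite index subgroup of $\SL_3(\Z)$ & $3$ & $3$\\
torsion-free cocompact lattice in $\SL_3(\R)$ & $3$ & $3$ or $4$\\
any lattice in $\SL_3(\R)$ & $3$ & $\geq 3$\\
\end{tabular}
\end{center}
Moreover, every infinite lattice with property (T) in a connected linear semisimple
real Lie group has ergodic dimension at least $3$.
\end{corollary}

The last assertion is false over $\mathbb{Q}_p$: the lattices of
$\SL_3(\mathbb{Q}_p)$ have property (T) and act properly on a building of dimension
$2$.

Here is an outline of the argument. As in Proposition~\ref{prop:known}, the
vanishing of $\beta_2^{(2)}$ forbids square-summable $2$-cycles in the bounded parts
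of a contractible field $\Sigma$ of dimension $2$, and our task is to produce such a
cycle. In place of a subgroup of the lattice, we use the closed subgroup
$\Aff\times\Aff$ of $\SL_3(\R)$. This is the subgroup through which Fisher and Whyte
\cite{FW} embedded $\mathbb{H}^2\times\mathbb{H}^2$ quasi-isometrically in
$\SL_3(\R)/\mathrm{SO}(3)$. It contains a coarse copy of a product of two trees
$T\times T$, which carries many square-summable $2$-cycles.

Since $\Sigma$ is only measurable, a chain map from $T\times T$ to $\Sigma$ is
bounded only outside a random set of cells of small density. The cycle has to avoid
this set completely. In Section~\ref{sec:trees} we show that this is possible if every
good vertex has mostly good children, in both directions. In
Section~\ref{sec:actions} we enlarge the bad set so that this holds, by constructing
a Margulis function, that is, a function that satisfies a contraction inequality of
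the kind used by Eskin, Margulis and Mozes \cite{EMM}. The proof is assembled in
Section~\ref{sec:lattices}.

The second step needs some care, because $\Aff\times\Aff$ is amenable and its
averaging operators have no spectral gap. They contract only functions with some
regularity along $\SL_3(\R)$, and the regularity deteriorates at each step. We
compensate for this by averaging over geometrically increasing times. The decay
estimate that we need is of a well-known type, and we prove it in
Appendix~\ref{app:decay}.

\section{Products of trees and square-summable cycles}\label{sec:trees}

Let $Q\geq 400$ be an integer and let $I=\{0,\dots,Q-1\}$. Call $T$ the tree whose
vertices are the finite words in the alphabet $I$, with an oriented edge $e_{ui}$ from
$u$ to $ui$ for every word $u$ and every $i\in I$. We write $|u|$ for the length of
$u$ and $\emptyset$ for the empty word. The square complex $T\times T$ is endowed with
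the maximum of the two tree metrics.

We identify a (possibly infinite) real $2$-chain $\sum z(u,v)\,e_u\times e_v$ with a
function $z$ on the vertices of $T\times T$ that vanishes whenever $u$ or $v$ is
empty. It is a cycle if and only if
\begin{equation}\label{eq:cycle}
z(u,v)=\sum_{i\in I}z(ui,v)=\sum_{j\in I}z(u,vj)\qquad\text{for all $u,v$.}
\end{equation}

\begin{definition}
A set $\Gg$ of vertices of $T\times T$ is \emph{thick} if, for every $(u,v)\in\Gg$,
at most $Q/4$ letters $i$ satisfy $(ui,v)\notin\Gg$ and at most $Q/4$ letters $j$
satisfy $(u,vj)\notin\Gg$.
\end{definition}

In the next lemma, vectors and matrices are given the Euclidean norm of their entries.

\begin{lemma}\label{lemma:matrix}
Let $\Gg$ be thick and let $(u,v)$ be any vertex. Set
\[
I'=\{i\,|\,(ui,v)\in\Gg\},\qquad I''=\{j\,|\,(u,vj)\in\Gg\},\qquad
E=\{(i,j)\,|\,(ui,vj)\in\Gg\}.
\]
Let $a,b\in\R^I$ be supported on $I'$ and $I''$ respectively and have the same sum
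$c$. Assume that $c=0$ if $(u,v)\notin\Gg$. Then there is a real matrix $Z$ supported
on $E$, with $\sum_j Z_{ij}=a_i$ and $\sum_i Z_{ij}=b_j$, such that
\[
\|Z\|^2\leq\frac{100}{Q}\left(\|a\|^2+\|b\|^2\right).
\]
\end{lemma}

\begin{proof}
Suppose first that $b=0$, so that $c=0$. We may assume that $I'$ is nonempty. For
$i,i'\in I'$, at least $Q/2$ letters $j$ satisfy both $(i,j)\in E$ and $(i',j)\in E$.
Let $p_{ii'}=p_{i'i}\in\R^I$ be the uniform probability vector on these letters, so
that $\|p_{ii'}\|^2\leq 2/Q$. Define
\[
Z_{ij}=\frac{1}{|I'|}\sum_{i'\in I'}(a_i-a_{i'})\,p_{ii'}(j)
\]
for $i\in I'$, and $Z_{ij}=0$ otherwise. This matrix is supported on $E$. Its row sums
are the $a_i$ because $c=0$, and its column sums vanish by antisymmetry in $(i,i')$.
By convexity,
\[
\|Z\|^2\leq\frac{2}{Q\,|I'|}\sum_{i,i'\in I'}(a_i-a_{i'})^2=\frac{4}{Q}\|a\|^2 .
\]
The case $a=0$ is symmetric.

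In general, set $Z^0=0$ if $c=0$. If $c\neq 0$, then $(u,v)\in\Gg$ and so
$|I'|,|I''|\geq 3Q/4$. Hence each row $i\in I'$ meets $E^0=E\cap(I'\times I'')$ in at
least $Q/2$ entries, and $|E^0|\geq Q^2/4$. Let $Z^0$ be equal to $c/|E^0|$ on $E^0$
and to $0$ elsewhere. In both cases, the inequality
$|c|\leq Q^{1/2}\min(\|a\|,\|b\|)$ gives
\[
\|Z^0\|\leq 2Q^{-1/2}\min(\|a\|,\|b\|).
\]
The vectors $a^0,b^0$ of row and column sums of $Z^0$ have norm at most
$Q^{1/2}\|Z^0\|$. Thus $a-a^0$ and $b-b^0$ are supported on $I'$ and $I''$, have sum
zero, and have norm at most $3\|a\|$ and $3\|b\|$. Adding to $Z^0$ the matrices
already constructed for the pairs $(a-a^0,0)$ and $(0,b-b^0)$, we get a solution with
$\|Z\|\leq Q^{-1/2}(8\|a\|+6\|b\|)$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:cycle}
Let $\Gg$ be a thick set that contains the four vertices $(i,j)$ with
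$i,j\in\{0,1\}$. Then there is a nonzero square-summable $2$-cycle $z$ on $T\times T$
such that $z(u,v)=0$ for all $(u,v)\notin\Gg$.
\end{proposition}

\begin{proof}
Say that $(u,v)$ has level $(|u|,|v|)$. Set $z=0$ on the levels $(m,0)$ and $(0,n)$.
On the level $(1,1)$, set $z(i,j)=(-1)^{i+j}$ if $i,j\in\{0,1\}$ and $z(i,j)=0$
otherwise. We define $z$ on the remaining levels $(m,n)$ by induction on $m+n$, in
such a way that $z$ vanishes outside $\Gg$ and each equality in \eqref{eq:cycle}
holds as soon as its terms are defined.

For every $(u,v)$ of level $(m-1,n-1)$, the vectors $a_i=z(ui,v)$ and $b_j=z(u,vj)$
satisfy the hypotheses of Lemma~\ref{lemma:matrix}, with $c=z(u,v)$. Setting
$z(ui,vj)=Z_{ij}$ completes the inductive step.

Let $\mathcal{E}_{m,n}$ be the sum of $z(u,v)^2$ over the level $(m,n)$. As
$Q\geq 400$, we have
\[
\mathcal{E}_{m,n}\leq\tfrac14\left(\mathcal{E}_{m,n-1}+\mathcal{E}_{m-1,n}\right)
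\qquad\text{for $m,n\geq1$ and $m+n\geq3$.}
\]
Therefore $\sum_{m+n=l}\mathcal{E}_{m,n}\leq\frac12\sum_{m+n=l-1}\mathcal{E}_{m,n}$
for $l\geq 3$, and $z$ is square-summable.
\end{proof}

Next we check that these cycles survive in any complex in which their support is
coarsely embedded. We write $C_\bullet$ for finite real chains. A simplicial chain
\emph{involves} a vertex $w$ if $w$ belongs to one of the simplices with nonzero
coefficient.

\begin{proposition}\label{prop:inject}
Let $K\subseteq T\times T$ be a subcomplex, let $\Sigma$ be a locally finite
simplicial complex and let $\Phi:C_\bullet(K)\to C_\bullet(\Sigma)$ be a chain map
that takes vertices to vertices. Suppose that there is an integer $D$ such that
\begin{itemize}
\item[(a)] $\|\Phi(\sigma)\|_1\leq D$ for every cell $\sigma$ of $K$;
\item[(b)] if $\Phi(\sigma)$ and $\Phi(\sigma')$ involve a common vertex, then
$\mathrm{diam}(\sigma\cup\sigma')\leq D$.
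\end{itemize}
Then $\Phi$ takes nonzero square-summable $2$-cycles of $K$ to nonzero
square-summable $2$-cycles of $\Sigma$.
\end{proposition}

\begin{proof}
By (b), each vertex of $\Sigma$ is involved in $\Phi(\sigma)$ for a uniformly bounded
number of cells $\sigma$. So $\Phi$ extends to a chain map on infinite chains, and by
(a) this extension preserves square-summability. It remains to prove that it is
injective on $2$-cycles.

Let $\Sigma'\subseteq\Sigma$ be the subcomplex generated by the simplices that occur
in the chains $\Phi(\sigma)$. For every vertex $w$ of $\Sigma'$, choose a cell of $K$
whose image involves $w$, and let $p(w)$ be a vertex of that cell. For a simplex
$\tau$ of $\Sigma'$, let $A(\tau)$ be the smallest product of two subtrees that
contains $p(w)$ for all the vertices $w$ of $\tau$. For a cell $\sigma$ of $K$, let
$N(\sigma)$ be its closed $D$-neighbourhood in $T\times T$, which is also a product of
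two subtrees. Both $A$ and $N$ respect inclusions of faces and have contractible
values. By (b),
\begin{equation}\label{eq:carrier}
A(\tau)\subseteq N(\sigma)\quad\text{whenever $\tau$ is a face of a simplex that
occurs in $\Phi(\sigma)$.}
\end{equation}

The acyclic carrier theorem \cite[\S13]{Mu} gives an augmentation-preserving chain map
$\Psi:C_\bullet(\Sigma')\to C_\bullet(T\times T)$ carried by $A$. By
\eqref{eq:carrier}, both $\Psi\Phi$ and the inclusion of $C_\bullet(K)$ are carried by
$N$. By the same theorem, they differ by a chain homotopy $h$ carried by $N$. Since
$T\times T$ has no $3$-cells,
\[
\Psi\Phi(\sigma)-\sigma=h(\partial\sigma)\qquad\text{for every square $\sigma$ of $K$.}
\]
A given cell of $T\times T$ lies in $N(\sigma)$ for finitely many $\sigma$, and so by
\eqref{eq:carrier} it lies in $A(\tau)$ for finitely many $\tau$. Hence $\Psi$, $h$ and
the identity above extend to infinite chains. For a $2$-cycle $z$ we obtain
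$\Psi(\Phi(z))=z$.
\end{proof}

\section{Ergodic actions of $\SL_3(\R)$}\label{sec:actions}

From now on, $G=\SL_3(\R)$ and $Q=2^{7224}$, so that $Q^{1/24}=2^{301}$. Set $q=2Q$.
Matrices are now given the operator norm.

As $G\cong\mathrm{PGL}_3(\R)$, the affine transformations of $\R^2$ can be regarded as
elements of $G$. Those of the form
$(x_1,x_2)\mapsto(\lambda_1x_1+r_1,\lambda_2x_2+r_2)$ with $\lambda_1,\lambda_2>0$
make up a closed subgroup, isomorphic to $\Aff\times\Aff$. We denote by
$n_k(r)=1+rE_{k3}$ the translation by $r$ in the $k$-th coordinate. For $i,j\in I$,
define
\[
s_i(x_1,x_2)=\Big(\frac{x_1+2i}{q},\,x_2\Big),\qquad
t_j(x_1,x_2)=\Big(x_1,\,\frac{x_2+2j}{q}\Big).
\]
Every $s_i$ commutes with every $t_j$. For a word $u=i_1\cdots i_m$, set
$s_u=s_{i_1}\cdots s_{i_m}$ and $t_u=t_{i_1}\cdots t_{i_m}$.

\begin{lemma}\label{lemma:proper}
For every relatively compact $C\subset G$, the pairs of vertices $(u,v),(u',v')$ such
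that $(s_ut_v)^{-1}s_{u'}t_{v'}\in C$ are at uniformly bounded distance in $T\times T$.
\end{lemma}

\begin{proof}
By symmetry, it is enough to bound the distance between $u$ and $u'$. The map
$s_u^{-1}s_{u'}$ of the first coordinate stays in a compact subset of $\Aff$. Its slope
is $q^{|u|-|u'|}$, so $|u|-|u'|$ is bounded. After cancelling the longest common
prefix, we may assume that $u$ and $u'$ are nonempty and begin with different letters.
The intervals $s_i([0,1])\subset[0,1]$ are at mutual distance at least $1/q$. Hence
$|s_u^{-1}s_{u'}(0)|=q^{|u|}\,|s_{u'}(0)-s_u(0)|\geq q^{|u|-1}$. This bounds $|u|$, and
so $|u'|$ too.
\end{proof}

Consider an ergodic measure preserving Borel right action of $G$ on a standard
probability space $(Y,\nu)$, and write $(\pi(g)\varphi)(y)=\varphi(yg)$. We measure the
regularity of $\varphi\in L^2(Y)$ by the (possibly infinite) norm
\[
\Ss(\varphi)=\|\varphi\|_2+\sup_{0\neq\xi\in\mathfrak{sl}_3(\R)}
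\frac{\|\pi(\exp\xi)\varphi-\varphi\|_2}{\|\xi\|}.
\]
For $g\in G$, real-valued $\varphi$ and a constant $c\geq 0$, we have
\begin{equation}\label{eq:norm}
\Ss(\pi(g)\varphi)\leq\|g\|\,\|g^{-1}\|\,\Ss(\varphi),\qquad
\Ss\big((\varphi-c)_+\big)\leq\Ss(\varphi),\qquad
\Ss\big(\varphi-\textstyle\int\varphi\big)\leq\Ss(\varphi).
\end{equation}
The first inequality follows from $\exp(\xi)g=g\exp(g^{-1}\xi g)$. The second holds
because $r\mapsto(r-c)_+$ is $1$-Lipschitz and vanishes at $0$. The third is clear.

The averages over the children of a vertex correspond to the operators
\[
M_1=\frac1Q\sum_{i\in I}\pi(s_i),\qquad M_2=\frac1Q\sum_{j\in I}\pi(t_j),\qquad
M=\frac{M_1+M_2}{2}.
\]
They commute, they preserve integrals and positivity, and they have norm at most $1$ on
$L^2(Y)$.

\begin{lemma}\label{lemma:average}
Let $\varphi$ be a real function with $\Ss(\varphi)<\infty$ and let $J\geq0$ be an
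integer. Then
\[
\Ss(M\varphi)\leq 8Q\,\Ss(\varphi)\qquad\text{and}\qquad
\big\|M^J\varphi-\textstyle\int\varphi\big\|_2\leq 7\,Q^{-J/12}\,\Ss(\varphi).
\]
\end{lemma}

\begin{proof}
The product $\|g\|\,\|g^{-1}\|$ does not change if the matrix $g$ is rescaled. The
usual affine $3\times3$ matrices of $s_i$ and $t_j$ have norm at most $2$, and their
inverses have norm at most $2q=4Q$. So the first inequality follows from
\eqref{eq:norm}.

For the second, we may assume that $\int\varphi=0$. If $u=i_1\cdots i_m$, then
$s_u=s_0^m\,n_1(r_u)$ with $r_u=\sum_l 2i_l\,q^{m-l}$. For fixed $m$, the $Q^m$
integers $r_u$ are distinct. By Proposition~\ref{prop:decay},
\begin{align*}
\|M_1^m\varphi\|_2^2
&\leq 13\,\Ss(\varphi)^2\,Q^{-2m}\sum_{|u|=|u'|=m}(1+|r_u-r_{u'}|)^{-1/3}\\
&\leq 13\,\Ss(\varphi)^2\,Q^{-m}\cdot 2\sum_{l=1}^{Q^m}l^{-1/3}
\ \leq\ 39\,Q^{-m/3}\,\Ss(\varphi)^2 .
\end{align*}
The same estimate holds for $M_2$. Finally, $M^J$ is a convex combination of the
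operators $M_1^mM_2^{J-m}$, and one of the two exponents is always at least $J/2$.
\end{proof}

We can now construct the Margulis function.

\begin{proposition}\label{prop:margulis}
Let $\varphi:Y\to[0,1]$ be a Borel function with $\Ss(\varphi)\leq 2^{-12}$. Then there
is a Borel function $f:Y\to[0,\infty]$ with $\int f\leq 1/8$ such that, at every point
of $Y$,
\[
f\geq\varphi\qquad\text{and}\qquad Mf\leq\frac{f+1}{16}.
\]
\end{proposition}

\begin{proof}
Let $L=16M$ and $J_k=2\cdot49^k$. Define
\[
\varphi_0=\varphi,\qquad
\varphi_{k+1}=\big(L^{J_k}\varphi_k-2^{-k-1}\big)_+,\qquad
f=\sum_{k\geq0}\ \sum_{j=0}^{J_k-1}L^j\varphi_k .
\]
By Lemma~\ref{lemma:average}, the operator $L$ multiplies $\Ss$ by at most
$128Q\leq Q^2$. Since $J_0+\dots+J_{k-1}\leq J_k/48$, it follows from \eqref{eq:norm}
that $\Ss(\varphi_k)\leq Q^{J_k/24}$.

We claim that $\int\varphi_k\leq64^{-J_k}$. For $k=0$ this follows from the hypothesis.
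Suppose that it holds for $k$. Then the mean value $c_k$ of $L^{J_k}\varphi_k$ is at
most $4^{-J_k}\leq2^{-k-1}$, and so $\varphi_{k+1}\leq|L^{J_k}\varphi_k-c_k|$. By
Lemma~\ref{lemma:average},
\[
\int\varphi_{k+1}\leq\|L^{J_k}\varphi_k-c_k\|_2
\leq7\cdot16^{J_k}\,Q^{-J_k/12}\,Q^{J_k/24}
\leq\big(112\cdot2^{-301}\big)^{J_k}\leq2^{-294J_k}=64^{-J_{k+1}},
\]
which proves the claim. As a consequence, $\int f\leq\sum_k4^{-J_k}\leq1/8$.

Clearly $f\geq\sum_k\varphi_k\geq\varphi$. Rearranging series with nonnegative terms,
we find
\[
Lf+\sum_{k\geq0}\varphi_k=f+\sum_{k\geq0}L^{J_k}\varphi_k
\leq f+\sum_{k\geq0}\big(\varphi_{k+1}+2^{-k-1}\big)
\leq f+1+\sum_{k\geq0}\varphi_k .
\]
Where $f$ is finite, so is $\sum_k\varphi_k$, and we get $Lf\leq f+1$. Elsewhere this
inequality is trivial.
\end{proof}

\begin{corollary}\label{cor:cycle}
Let $\varphi$ be as in Proposition~\ref{prop:margulis}. For all $y$ in a subset of $Y$
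of measure at least $1/2$, there is a nonzero square-summable $2$-cycle $z$ on
$T\times T$ such that $\varphi(y\,s_ut_v)<1$ whenever $z(u,v)\neq0$.
\end{corollary}

\begin{proof}
Let $\Gg_y=\{(u,v)\,|\,f(y\,s_ut_v)<1\}$. At a point where $f<1$, both $M_1f$ and
$M_2f$ are at most $2Mf<1/4$. Since $s_{ui}t_v=s_ut_v\,s_i$ and
$s_ut_{vj}=s_ut_v\,t_j$, this shows that $\Gg_y$ is thick for every $y$. Moreover,
$\nu\{f\geq1\}\leq1/8$ and $\nu$ is invariant. So, with probability at least $1/2$, the
set $\Gg_y$ contains the four vertices $(i,j)$ with $i,j\in\{0,1\}$. Now apply
Proposition~\ref{prop:cycle} and use $\varphi\leq f$.
\end{proof}

\section{Lattices in $\SL_3(\R)$}\label{sec:lattices}

Consider a free p.m.p.\ action of a countable group $\Gamma$ on a standard probability
space $(X,\mu)$.

\begin{definition}[\cite{Ga02}]
A \emph{$\Gamma$-field of complexes} $\Sigma$ over $X$ consists of
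\begin{itemize}
\item[-] a standard Borel $\Gamma$-space $\mathcal{V}$ that admits a Borel fundamental
domain $\mathcal{D}$, with an equivariant Borel map $\mathcal{V}\to X$ whose fibres are
countable;
\item[-] an invariant Borel family of simplicial complexes $\Sigma_x$, the vertex set
of $\Sigma_x$ being the fibre of $\mathcal{V}$ over $x$.
\end{itemize}
It is contractible (resp.\ of dimension at most $d$) if almost every $\Sigma_x$ is so.
\end{definition}

Thus $\ergdim(\Gamma)\leq d$ means that some free p.m.p.\ action carries a contractible
field of dimension at most $d$. After discarding an invariant null set, we will always
assume that all stabilizers are trivial and that the conditions on $\Sigma_x$ hold for
every $x$.

The following monotonicity property is standard.

\begin{lemma}\label{lemma:monotone}
Let $\Gamma$ be a lattice and $\Lambda$ a discrete subgroup of a connected Lie group
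$H$. Then $\ergdim(\Lambda)\leq\ergdim(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a contractible $\Gamma$-field over $X$. Right multiplication on $H$
defines a free p.m.p.\ action of $\Lambda$ on $\Gamma\backslash(X\times H)$. Over this
space, $\Gamma\backslash(\Sigma\times H)$ is an invariant family of complexes, each
isomorphic to some $\Sigma_x$. Its vertex space is
$\Gamma\backslash(\mathcal{V}\times H)\cong\mathcal{D}\times H$, on which $\Lambda$
acts with a Borel fundamental domain.
\end{proof}

Suppose now that $\Gamma$ is finitely generated, and fix a left-invariant word metric
on it. By the Lusin--Novikov theorem, $\mathcal{D}$ embeds in $X\times\N$ over $X$. So
we can regard every $\Sigma_x$ as a simplicial complex with vertices in
$\Gamma\times\N$, in such a way that $\Sigma_{\gamma x}=\gamma\Sigma_x$.

For $R\in\N$, let $\Sigma^R_x\subseteq\Sigma_x$ consist of the simplices whose vertices
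have $\N$-coordinates at most $R$ and $\Gamma$-coordinates at mutual distance at most
$2R$. The fields $\Sigma^R$ exhaust $\Sigma$. They are uniformly locally bounded in the
sense of \cite{Ga02}: vertices lie in boundedly many simplices and have a fundamental
domain of finite measure. Denote by $\overline{H}{}^{(2)}_p(\Sigma^R)$ the direct
integral over $X$ of the reduced $\ell^2$-homology spaces of the $\Sigma^R_x$, and by
$\dim$ the von Neumann dimension associated with the orbit equivalence relation.

We will use two results on $\ell^2$-Betti numbers.

\begin{theorem}[{Gaboriau \cite[\S3]{Ga02}}]\label{theorem:gaboriau}
If $\Sigma$ is a contractible $\Gamma$-field, then
\[
\beta^{(2)}_p(\Gamma)=\sup_R\ \inf_{R'\geq R}\ \dim\,\overline{\mathrm{Im}}
\Big(\overline{H}{}^{(2)}_p(\Sigma^R)\longrightarrow
\overline{H}{}^{(2)}_p(\Sigma^{R'})\Big).
\]
\end{theorem}

\begin{theorem}[Borel \cite{Bo63,Bo85}]\label{theorem:borel}
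Let $H$ be a connected linear semisimple Lie group with maximal compact subgroup $H_c$.
Then $H$ has cocompact lattices. Such a lattice has $\beta^{(2)}_p>0$ if and only if
$H$ and $H_c$ have the same complex rank and $2p=\dim H/H_c$.
\end{theorem}

In particular, cocompact lattices of $G=\SL_3(\R)$ have $\beta^{(2)}_2=0$. We can now
answer Question~\ref{question}.

\begin{theorem}\label{maintheorem}
Every lattice in $\SL_3(\R)$ has ergodic dimension $3$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:monotone}, all the lattices of $G$ have the same ergodic dimension.

The group $\SL_3(\Z)$ acts with finite stabilizers on a contractible simplicial complex
$W$ of dimension $3$ \cite{So}. For any free p.m.p.\ action on $X$, the diagonal action
makes $X\times W$ a contractible field, because free actions of finite groups have Borel
fundamental domains. This gives the upper bound.

For the lower bound, let $\Gamma$ be a cocompact lattice and suppose that some free
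p.m.p.\ action on $(X,\mu)$ carries a contractible field $\Sigma$ of dimension at most
$2$. Passing to an ergodic component, we may assume that the action is ergodic.

As there are no $3$-simplices, $\overline{H}{}^{(2)}_2(\Sigma^R)$ is the direct
integral of the spaces of square-summable $2$-cycles of the $\Sigma_x^R$, and it injects
in $\overline{H}{}^{(2)}_2(\Sigma^{R'})$ for $R'\geq R$. By
Theorems~\ref{theorem:gaboriau} and~\ref{theorem:borel}, it has dimension zero, and so
it vanishes. In other words,
\begin{equation}\label{eq:nocycle}
\text{for all $R$ and almost all $x$, every square-summable $2$-cycle of $\Sigma^R_x$
is zero.}
\end{equation}
We will contradict this statement.

\smallskip
\emph{Step 1: a measurable chain map.}
Let $C_k(\Gamma)=\Z[\Gamma^{k+1}]$ be the homogeneous bar complex. We construct chain
maps $\theta_x:C_k(\Gamma)\to C_k(\Sigma_x;\Z)$ in degrees $k\leq2$, which are Borel in
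$x$, send the elements of $\Gamma$ to vertices and satisfy
\[
\theta_{\gamma x}(\gamma c)=\gamma\,\theta_x(c).
\]
Thanks to this formula, it is enough to define $\theta_x(c)$ for the tuples $c$ with
first entry $1$. Fix enumerations of $\Gamma\times\N$ and of the finite integral
simplicial chains with vertices in $\Gamma\times\N$. Let $\theta_x(1)$ be the first
vertex of $\Sigma_x$. For $k=1$ and then $k=2$, let $\theta_x(c)$ be the first
$k$-chain of $\Sigma_x$ with boundary $\theta_x(\partial c)$. It exists because
$\Sigma_x$ is contractible.

\smallskip
\emph{Step 2: the bad set.}
Choose a relatively compact Borel set $\Ff\subset G$ with
$G=\coprod_{\gamma\in\Gamma}\gamma\Ff$. For $g\in G$, let $[g]\in\Gamma$ be defined by
$g\in[g]\Ff$. The group $G$ acts on the right on
\[
Y=\Gamma\backslash(X\times G)\cong X\times\Ff
\]
and preserves the normalized product measure $\nu$. This action is ergodic, because a
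$G$-invariant function on $Y$ comes from a $\Gamma$-invariant function on $X$.

Fix a compact symmetric neighbourhood $U$ of the identity in $G$ and a smooth
probability density $\rho$ supported in $U$. Consider the finite sets
\[
\Omega=\{1,\ s_i^{-1},\ t_j^{-1},\ s_i^{-1}t_j^{-1}\,|\,i,j\in I\},\qquad
F=\Gamma\cap\Ff\,U\,\Omega\,\Ff^{-1}.
\]
Let $X_R$ be the set of all $x$ with the following property: for every $k\leq2$ and
every $c\in F^{k+1}$, the chain $\theta_x(c)$ has $\ell^1$-norm at most $R$ and involves
only vertices $(\gamma,n)$ with $d(1,\gamma)\leq R$ and $n\leq R$. There are finitely
many such $c$, and so $\mu(X_R)\to1$ as $R\to\infty$. Define
\[
B=\{\Gamma(x,g)\in Y\,|\,[g]^{-1}x\notin X_R\},\qquad
\varphi(y)=\int_G\rho(h)\,\mathbf{1}_B(yh)\,dh .
\]
We have $\nu(B)=1-\mu(X_R)$ and $\|\varphi\|_2\leq\nu(B)^{1/2}$. Moreover,
\[
\|\pi(\exp\xi)\varphi-\varphi\|_2
\leq\|\rho(\exp(-\xi)\,\cdot\,)-\rho\|_{L^1(G)}\ \nu(B)^{1/2}
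\leq C_\rho\,\|\xi\|\,\nu(B)^{1/2},
\]
where $C_\rho$ depends only on the $L^1$-norms of the first derivatives of $\rho$. Hence
we can fix $R$ so large that $\Ss(\varphi)\leq2^{-12}$.

By Corollary~\ref{cor:cycle} and \eqref{eq:nocycle}, we can find $y=\Gamma(x,g)$ and a
nonzero square-summable $2$-cycle $z$ on $T\times T$ such that:
\begin{itemize}
\item[-] $\varphi(y\,s_ut_v)<1$ whenever $z(u,v)\neq0$;
\item[-] $\Sigma^R_x$ has no nonzero square-summable $2$-cycle.
\end{itemize}

\smallskip
\emph{Step 3: pushing the cycle forward.}
Let $K\subseteq T\times T$ be the union of the closed squares $e_u\times e_v$ with
$z(u,v)\neq0$. Set $\gamma_{u,v}=[g\,s_ut_v]$. We map the cellular chains of $K$ to
$C_\bullet(\Gamma)$ by sending the vertex $(u,v)$ to $\gamma_{u,v}$, an oriented edge to
the ordered pair of the images of its endpoints, and the square $e_{ui}\times e_{vj}$ to
\[
(\gamma_{u,v},\gamma_{ui,v},\gamma_{ui,vj})-(\gamma_{u,v},\gamma_{u,vj},\gamma_{ui,vj}).
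\]
This is a chain map. Composing it with $\theta_x$ and extending scalars, we get a chain
map $\Phi:C_\bullet(K)\to C_\bullet(\Sigma_x)$ that takes vertices to vertices.

Let $\sigma$ be a cell of $K$. It lies in a closed square $e_u\times e_v$ with
$z(u,v)\neq0$. As $\varphi(y\,s_ut_v)<1$, there is $h\in U$ such that
$y\,s_ut_vh\notin B$. So the element $\delta_\sigma=[g\,s_ut_vh]$ of $\Gamma$ satisfies
\begin{equation}\label{eq:centre}
\delta_\sigma^{-1}x\in X_R\qquad\text{and}\qquad g\,s_ut_v\in\delta_\sigma\Ff\,U .
\end{equation}
The four corners of the square are sent to elements $[g\,s_ut_v\,\omega]$ with
$\omega\in\Omega$. By the second part of \eqref{eq:centre}, they belong to
$\delta_\sigma F$. Since
$\theta_x(c)=\delta_\sigma\,\theta_{\delta_\sigma^{-1}x}(\delta_\sigma^{-1}c)$, the first
part of \eqref{eq:centre} shows that $\|\Phi(\sigma)\|_1\leq2R$, and that
$\Phi(\sigma)$ involves only vertices $(\gamma,n)$ with $d(\delta_\sigma,\gamma)\leq R$
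and $n\leq R$. In particular, $\Phi$ takes values in the chains of the locally finite
complex $\Sigma^R_x$.

Suppose that $\Phi(\sigma)$ and $\Phi(\sigma')$ involve a common vertex, and let
$e_u\times e_v$ and $e_{u'}\times e_{v'}$ be the squares chosen for $\sigma$ and
$\sigma'$. Then $\delta_\sigma^{-1}\delta_{\sigma'}$ lies in the ball
$\Gamma_{2R}\subset\Gamma$ of radius $2R$ about the identity. By \eqref{eq:centre},
\[
(s_ut_v)^{-1}s_{u'}t_{v'}\in U\,\Ff^{-1}\,\Gamma_{2R}\,\Ff\,U ,
\]
which is a fixed relatively compact set. By Lemma~\ref{lemma:proper}, the diameter of
$\sigma\cup\sigma'$ is uniformly bounded.

Thus Proposition~\ref{prop:inject} applies, and $\Phi(z)$ is a nonzero square-summable
$2$-cycle of $\Sigma^R_x$. This contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincorollary}]
The ergodic dimensions and the lower bounds in the table are given by
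Theorem~\ref{maintheorem}. The field $X\times W$ gives the upper bound $3$ for every
free p.m.p.\ action of a subgroup of $\SL_3(\Z)$. A torsion-free cocompact lattice is
the fundamental group of a closed aspherical $5$-manifold, so the upper bound $4$ follows
from the theorem of \cite{CGMT} recalled in the introduction.

Now let $\Gamma$ be an infinite lattice with property (T) in a connected linear
semisimple Lie group $H$. Then $H$ has a noncompact simple factor with property (T).
Either this factor is locally isomorphic to $\mathrm{Sp}(n,1)$ with $n\geq2$ or to
$F_{4(-20)}$, or it has real rank at least $2$. In the latter case its Lie algebra
contains $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$ (see \cite{BHV} for these facts).
Connected semisimple subgroups of a linear group are closed. Hence $H$ has a closed
subgroup that is isomorphic to $\SL_3(\R)$, or locally isomorphic to one of
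$\mathrm{Sp}_4(\R)$, $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$. Let $\Lambda$ be a cocompact
lattice in this subgroup.

In the first case, $\ergdim(\Lambda)=3$ by Theorem~\ref{maintheorem}. In the other three,
Theorem~\ref{theorem:borel} gives $\beta^{(2)}_p(\Lambda)>0$ for $p=3$, $2n$ and $8$
respectively, so $\ergdim(\Lambda)\geq3$ by Theorem~\ref{theorem:gaboriau}. We conclude
by Lemma~\ref{lemma:monotone}.
\end{proof}

\appendix

\section{About the decay of some matrix coefficients}\label{app:decay}

It is well known that the matrix coefficients of $\SL_3(\R)$ decay at a polynomial rate
which does not depend on the representation. Here we derive the explicit form used in
Lemma~\ref{lemma:average}. The argument, which restricts the representation to
$\SL_2(\R)\ltimes\R^2$, is adapted from Howe and Tan \cite[Ch.~V]{HT}. We keep the
notation of Section~\ref{sec:actions}.

\begin{proposition}\label{prop:decay}
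If $\int\varphi=0$ and $\Ss(\varphi)<\infty$, then for $k=1,2$ and all $r\in\R$
\[
|\langle\pi(n_k(r))\varphi,\varphi\rangle|\leq13\,(1+|r|)^{-1/3}\,\Ss(\varphi)^2 .
\]
\end{proposition}

\begin{proof}
The two cases are symmetric, so let $k=1$. The copy of $\SL_2(\R)$ on the first and
third coordinates contains $n_1(r)$. It normalizes the subgroup
$V=\{1+aE_{12}+bE_{32}\}\cong\R^2$ and acts on it by the standard representation.

Let $\mathcal{H}\subset L^2(Y)$ be the space of complex functions of mean zero. By
ergodicity, it has no nonzero $G$-invariant vector. By the Howe--Moore theorem \cite{HM},
its matrix coefficients vanish at infinity, and so it has no nonzero $V$-invariant vector
either. Therefore the spectral measure of $V$ on $\mathcal{H}$ has no atom at the origin
of the dual plane $\widehat{V}$. It induces a projection-valued measure $P$ on the
projective line $\mathbb{P}(\widehat{V})$, which we view as a circle with the angular
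metric. For $g\in\SL_2(\R)$ we have $\pi(g)P(A)\pi(g)^{-1}=P(gA)$, where $g$ acts on
$\widehat{V}$ by its inverse transpose.

We first show that, for every $\psi\in\mathcal{H}$ and every arc $A$ of length at most
$\alpha>0$,
\begin{equation}\label{eq:arc}
\|P(A)\psi\|_2\leq4\,\alpha^{1/3}\,\Ss(\psi).
\end{equation}
We may assume that $\alpha\leq1$. Let $m=\lfloor\alpha^{-2/3}\rfloor$. As
$2m\alpha\leq2$, the rotations of $A$ by the angles $0,2\alpha,\dots,2(m-1)\alpha$ are
pairwise disjoint. So one of these rotations $\kappa\in\mathrm{SO}(2)$ satisfies
$\|P(\kappa A)\psi\|_2\leq m^{-1/2}\|\psi\|_2$. Then
\[
\|P(A)\psi\|_2=\|P(\kappa A)\pi(\kappa)\psi\|_2
\leq\|P(\kappa A)\psi\|_2+\|\pi(\kappa)\psi-\psi\|_2
\leq\big(m^{-1/2}+2m\alpha\big)\,\Ss(\psi),
\]
which gives \eqref{eq:arc}.

Now let $d=\mathrm{diag}(\lambda,\lambda^{-1})\in\SL_2(\R)$ with $\lambda\geq1$. In the
coordinates $(\eta_1,\eta_2)$ of $\widehat{V}$, it maps the complement of the arc
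$A=\{\lambda|\eta_2|\leq|\eta_1|\}$ onto the arc $A'=\{\lambda|\eta_1|<|\eta_2|\}$. Both
arcs have length at most $2/\lambda$. Hence, for $\psi,\psi'\in\mathcal{H}$,
\[
|\langle\pi(d)\psi,\psi'\rangle|
\leq\|P(A)\psi\|_2\,\|\psi'\|_2+\|\psi\|_2\,\|P(A')\psi'\|_2
\leq8\,(2/\lambda)^{1/3}\,\Ss(\psi)\,\Ss(\psi').
\]
Finally, write $n_1(r)=\kappa\,d\,\kappa'$ with $\kappa,\kappa'\in\mathrm{SO}(2)$ and
$\lambda=\|n_1(r)\|\geq(1+|r|)/2$. Rotations preserve $\Ss$ and $8\cdot4^{1/3}<13$, so
the result follows.
\end{proof}

\end{document}
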